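\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\def\F{\mathbb F}\def\Z{\mathbb Z}\def\C{\mathbb C}\def\Q{\mathbb Q}
\def\P{\mathbb P}\def\W{\mathbb W}\def\1{{\bf 1}}
\def\B{\mathcal B}\def\D{\mathcal D}\def\E{\mathcal E}\def\L{\mathcal L}
\def\O{\mathcal O}\def\Y{\mathcal Y}\def\G{\mathcal G}
\def\wt{\operatorname{wt}}\def\tr{\operatorname{tr}}\def\Res{\operatorname{Res}}
\def\End{\operatorname{End}}\def\Hom{\operatorname{Hom}}\def\gr{\operatorname{gr}}
\def\e{\epsilon}\def\la{\lambda}

\begin{document}

\begin{center}
{\Large\bf Modular vertex operator algebras, modular tensor categories and the Verlinde formula}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
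Let $V$ be a simple, self-dual, rational and $C_2$-cofinite vertex operator algebra of CFT type over $\overline{\F}_p$, $p$ odd, on which the changes of coordinate act. There are two main results. (1) The irreducible $V$-modules have canonical rational conformal weights, and all compositions of intertwining operators are algebraic functions. (2) The $V$-modules form a modular tensor category, which lifts to characteristic zero. In particular, the fusion rules satisfy the Verlinde formula. We also show that the Fibonacci fusion rule never occurs when $p\equiv\pm2\pmod 5$.
\end{abstract}

\section{Introduction}

This paper is concerned with the fusion product for vertex operator algebras in odd characteristic $p$. Dong and Ren \cite{DR1,DR2} introduced fusion rules in this setting and computed them for $L(\frac12,0)$. Dong, Lam and Ren \cite{DLR} based their theory of modular framed vertex operator algebras on that computation. Our purpose is to give the general theory.

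Over $\C$ the general theory is due to Huang, building on his work with Lepowsky \cite{HL,H1,H2}. The modules of a simple, self-dual, rational and $C_2$-cofinite vertex operator algebra of CFT type form a modular tensor category, and the fusion rules are given by the Verlinde formula
\begin{equation}\label{ver}
N_{ij}^k=\sum_m\frac{S_{im}S_{jm}\overline{S_{km}}}{S_{0m}}.
\end{equation}
The proof is analytic, and its basic tools are missing in characteristic $p$. There is no analytic continuation, a differential equation determines its solutions only up to functions of $z^p$, and an eigenvalue of $L(0)$ is only a residue class. To our knowledge, no tensor category has been constructed from a general rational vertex operator algebra in positive characteristic.

We prove that Huang's theorem nevertheless holds over $\overline\F_p$ (Theorem \ref{main}). Each irreducible module $M$ has a canonical weight $h_M\in\Q$ with denominator prime to $p$. The modules form a modular tensor category with twist $e^{2\pi ih_M}$, and this category lifts to $\C$, so that (\ref{ver}) holds for the integers $N_{ij}^k$. We do not assume that $V$ comes from characteristic zero. Besides the usual hypotheses we assume that the group of coordinate changes acts on $V$, and not only its Lie algebra. Over $\C$ this is automatic. We do not treat $p=2$ or fields transcendental over $\F_p$.

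The proof has three steps. Rationality forces the divided powers of $L(-1)$ to act on every module, so that conformal blocks carry an action of all differential operators, that is, a stratification. A stratified bundle on a projective variety over a finite field has finite monodromy. Hence the blocks are algebraic, the covers on which they live lift to $\C$, and paths there give the associativity and the braiding. Finally, a transparent module would produce a cyclic \'etale cover of the universal elliptic curve. Covers of degree prime to $p$ are excluded by a theorem of Igusa, and covers of degree $p$ by the supersingular curves.

The categories obtained in this way are subject to a constraint with no counterpart over $\C$. If $p\equiv\pm2\pmod5$, no irreducible module satisfies $X\boxtimes X\cong V\oplus X$ (Theorem \ref{fib}). This applies to the exceptional prime $7$ of \cite{DR2,DLR}, at which $\frac12$ equals the Lee--Yang central charge $-\frac{22}5$.

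The closest earlier work is that of Griffin \cite{G1,G2} on Zhu algebras and sheaves of coinvariants for modular vertex algebras. Our finiteness and sewing statements overlap with that theory, and we prove the cases that we need. Their proofs adapt characteristic zero methods from \cite{Z,GN,Li,H1,DGT}. The rationality of the weights follows Vafa's argument \cite{V}, and the finiteness of monodromy follows Esnault and Mehta \cite{EM}. Rigidity comes from a theorem of Etingof and Penneys \cite{EP}. The use of two-point functions on a torus to prove nondegeneracy goes back to Moore and Seiberg \cite{MS} and to Huang.

The paper is organized as follows. Section 2 fixes the hypotheses and defines $p$-adic weights. Conformal blocks on the line are studied in Section 3 and sewn in Section 4. Section 5 proves algebraicity, and Section 6 constructs the ribbon structure. Section 7 deals with elliptic curves. The main theorem is completed in Section 8.

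Throughout, $p$ is an odd prime and $\F=\overline\F_p$.

\section{Basics}

We use the definitions of \cite{DR1,DLR}. Modules are admissible unless they are called weak, and homomorphisms need not preserve degrees. Let ${\rm Aut}$ be the group scheme of series $\rho=a_1x+a_2x^2+\cdots$ with $a_1$ invertible, and put $\rho_x(y)=\rho(x+y)-\rho(x)$. Write
$$\tau_b(x)=x+b,\qquad \delta_\la(x)=\la x,\qquad \sigma_a(x)=x/(1-ax).$$
We fix a vertex operator algebra $V$ over $\F$ with the following properties.

\begin{itemize}
\item[(A1)] $V=\bigoplus_{n\ge0}V_n$ is simple and rational, $V_0=\F\1$, and the span $C_2(V)$ of the $u_{-n}v$ with $n\geq2$ has finite codimension.
\item[(A2)] There is a rational representation $U$ of ${\rm Aut}$ on $V$ such that $U(\delta_\la)=\la^n$ on $V_n$ and
\begin{equation}\label{cc}
U(\rho)Y(v,x)U(\rho)^{-1}=Y(U(\rho_x)v,\rho(x)).
\end{equation}
\item[(A3)] $V$ is isomorphic to its contragredient $V'$.
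\end{itemize}
Contragredients are defined as in \cite{FHL,LM}, with $e^{aL_1}=U(\sigma_a)$. Over $\C$, (\ref{cc}) is Huang's change of variable formula \cite[Ch.~6]{FB}. It shows that a $\Z_{(p)}$-form generated by $\omega$ and primary vectors is stable under ${\rm Aut}$. So (A2) holds for the reduction of any such form.

We recall some facts from \cite{DR1} and \cite[Section 2]{DLR}. The algebras $V$ and $V\otimes V$ are rational. There are finitely many irreducible $V$-modules $M=\bigoplus_{d\ge0}M(d)$, each $M(d)$ is finite dimensional, and $M\mapsto M(0)$ is a bijection onto the simple $A(V)$-modules. A weak module generated by vectors that are killed by the degree lowering modes is a quotient of an admissible module. The submodule generated by a vector $m$ is spanned by the $v_nm$. It follows that $M(0)$ is the common kernel of the lowering modes, that $M$ is simple as a weak module, and that $\End M=\F$.

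Choose homogeneous $a^1,\dots,a^r$ of positive weight spanning $V$ modulo $C_2(V)+\F\1$. Following \cite{GN}, filter an irreducible module $M$ by the spans of the vectors $v^1_{n_1}\cdots v^s_{n_s}m$ with $m\in M(0)$ and $\sum\wt v^j\le w$. Let $C_1(M)$ be spanned by the $v_{-k}m$ with $k\geq1$ and $\wt v>0$.

\begin{lem}\label{gr}
The space $\gr M$ is generated by $M(0)$ under the symbols of the modes $a^i_n$. These symbols commute, are nilpotent, and vanish for $n\ge\wt a^i-1$. In particular, $\dim M/C_1(M)<\infty$.
\end{lem}
\begin{proof}
By the commutator and associator formulas, symbols commute, the modes of $C_2(V)$ have zero symbol, and the symbol of $Y(u_{-1}v,x)$ is the product of those of $Y(u,x)$ and $Y(v,x)$. A mode with $n\geq\wt a^i-1$ preserves $M(0)$, so its symbol is zero. Since $(a^i_{-1})^N\1\in C_2(V)$ for large $N$, the symbol of $Y(a^i,x)$ is a nilpotent Laurent series, and its coefficients are nilpotent. Only finitely many nonzero symbols have $n\geq0$.
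\end{proof}

\begin{lem}\label{ff}
$V$ and its irreducible modules are defined over a finite field.
\end{lem}
\begin{proof}
By induction, a vector of weight $w$ is a combination of monomials $a^{i_1}_{n_1}\cdots a^{i_s}_{n_s}\1$ with $\sum\wt a^{i_j}\le w$. Choose such expressions for the $a^i_na^j$ with $n\geq0$, and let $k$ be a finite field containing their coefficients. Let $V_k$ be the $k$-span of all monomials. In a monomial of degree $0$ we can move a mode with $n\geq0$ to the right, and the commutators have smaller total weight. Hence $V_k\cap V_0=k\1$.

Suppose $\sum\la_jv_j=0$, with $v_j\in V_k$ of equal weight and the $\la_j$ independent over $k$. Then each product of modes $a^i_n$ that takes the $v_j$ into $V_0$ kills every $v_j$. As $V$ is simple, $v_j=0$. So $V=V_k\otimes\F$. The same argument applies to $M$, once $k$ is enlarged so that $A(V_k)$ acts on $M(0)$ by matrices over $k$.
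\end{proof}

\begin{lem}\label{impl}
Let $M$ be irreducible, $R$ a commutative $\F$-algebra, and $g\in R[[x]]$ with $g(0)$ nilpotent and $g'(0)$ invertible. There is an $R$-linear automorphism $U(g)$ of $M\otimes R$, unique up to $R^\times$, which satisfies {\rm(\ref{cc})} with $\rho=g$. If $g$ is a polynomial congruent to $x$ modulo nilpotents, then $U(g)$ changes degrees by bounded amounts.
\end{lem}
\begin{proof}
Uniqueness follows from $\End M=\F$. For $\delta_\la$ take $\la^{\deg}$. It remains to treat $g=\tau_b$ and $g=x+\sum_{j\geq2}a_jx^j$. First let $R=\F[b]/(b^n)$ or $R=\F[a_2,\dots,a_n]/(a_2,\dots,a_n)^n$, graded by $\deg b=-1$ and $\deg a_j=j-1$.

The fields $Y^g(v,x)=Y(U(g_x)v,g(x))$ on $M\otimes R$ are mutually local. They satisfy associativity because (\ref{cc}) gives
$$Y(U(g_{x+y})u,g_x(y))U(g_x)v=U(g_x)Y(u,y)v.$$
With the total grading, they make $M\otimes R$ an admissible module filtered by $\dim R$ copies of $M$. By rationality it is $M\otimes H$ for a graded $R$-module $H$ with $\dim H=\dim R$ and $H\otimes_R\F=\F$. So $H$ is free of rank one, and there is a unique $U(g)$ of total degree $0$ that is congruent to $1$. These operators are compatible as $n$ grows. By homogeneity their matrix coefficients are polynomials in $b$ or in the $a_j$, so they can be specialized.
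\end{proof}

We write $e^{bL_{-1}}$ and $e^{aL_1}$ for the homogeneous operators $U(\tau_b)$ and $U(\sigma_a)$ just constructed. By uniqueness they are one-parameter groups. We have
\begin{equation}\label{gauss}
\sigma_a\tau_b=\tau_{b'}\,\delta_{(1-ab)^{-2}}\,\sigma_{a'},\qquad a'=\frac a{1-ab},\quad b'=\frac b{1-ab}.
\end{equation}

\begin{lem}\label{weight}
There is a unique $h_M\in\Z_p$ such that, with $L_0=h_M+\deg$, the operators $e^{bL_{-1}}\la^{L_0}e^{aL_1}$ {\rm(}$a,b,\la-1$ nilpotent{\rm)} form a representation of the formal M\"obius group. Moreover, $h_V=0$ and $h_{M'}=h_M$.
\end{lem}
\begin{proof}
By Lemma \ref{impl} and homogeneity,
$$e^{aL_1}e^{bL_{-1}}=c(ab)\,e^{b'L_{-1}}(1-ab)^{-2\deg}e^{a'L_1}$$
for a power series $c$. Thus $c(ab)$ is the compression of the left side to $M(0)$. Multiplying on the right by $e^{b_1L_{-1}}$ and compressing gives $c(a(b+b_1))=c(ab)c(a'b_1)$. Since $1-a(b+b_1)=(1-ab)(1-a'b_1)$, the series $c(u)$ is a character of the formal multiplicative group evaluated at $1-u$. Hence $c(u)=(1-u)^{-2h_M}$ for a unique $h_M\in\Z_p$. Clearly $c=1$ for $V$. Passing to $M'$ transposes and exchanges the two one-parameter groups, which does not change $c$.
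\end{proof}

\section{Conformal blocks on the line}

Let $M_1,\dots,M_n,N$ be modules, and let $N^*$ be the graded dual of $N$, with modes acting on the right. Let $z_1,\dots,z_n\in R$ have invertible differences $z_{ij}=z_i-z_j$. For $v\in V$ and $f\in R[x,(x-z_i)^{-1}]$ put
$$v[f]_i=\Res_yf(z_i+y)Y(v,y),\qquad v[f]_\infty=\Res_xf(x)Y(v,x),$$
where $f$ is expanded in powers of $x^{-1}$ in the second formula. A \emph{block} of type $(M_1,\dots,M_n;N)$ at $z$ is a linear map $\Phi:N^*\otimes M_1\otimes\cdots\otimes M_n\to R$ such that
\begin{equation}\label{ward}
\Phi(\xi\,v[f]_\infty,m_1,\dots,m_n)=\sum_i\Phi(\xi,m_1,\dots,v[f]_im_i,\dots,m_n).
\end{equation}
By the residue theorem, this says that the $n+1$ series obtained by inserting $Y(v,\cdot)$ are the expansions of a single element of $R[x,(x-z_i)^{-1}]$. We also regard $\Phi$ as a map from $\bigotimes M_i$ to the completion of $N\otimes R$. From now on the modules are irreducible, and $h_i=h_{M_i}$.

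\begin{lem}\label{coh}
Modulo the relations {\rm(\ref{ward})}, $N^*\otimes\bigotimes M_i\otimes R$ is generated by a fixed finite set of tensors with $\xi\in N(0)^*$.
\end{lem}
\begin{proof}
For $d>0$, the space $N(d)^*$ is spanned by vectors $\xi v_j$ with $j\geq\wt v$ and $\xi$ of lower degree. Using $f=x^j$, we reduce to $\xi\in N(0)^*$. If $m_i=v_{-k}m'$ with $k\geq1$ and $\wt v>0$, use $f=(x-z_i)^{-k}$. The term at infinity vanishes, and the other terms have smaller $\sum\deg m_j$. Now apply Lemma \ref{gr}.
\end{proof}

A \emph{stratification} of a coherent sheaf on a smooth variety is a compatible system of identifications between its pull-backs along infinitesimally close points. Equivalently, it is an action of all differential operators, including divided powers. A stratified coherent sheaf is locally free \cite[Section 2]{BO}.

For nilpotent $\e_i$, the map $\Phi\mapsto\Phi\circ\bigotimes e^{\e_iL_{-1}}$ takes blocks at $z$ to blocks at $z+\e$. By Lemma \ref{coh}, the blocks therefore form a stratified vector bundle $\B$ on the configuration space of $n$ points. A section is \emph{horizontal} if $\Phi_{z+\e}=\Phi_z\circ\bigotimes e^{\e_iL_{-1}}$.

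The divided powers of $L(-1)$ need not be modes of $\omega$, so the following invariance does not follow directly from (\ref{ward}).

\begin{prop}\label{cov}
For nilpotent $b$ and $\la-1$, the stratification satisfies
$$\Phi_{z+(b,\dots,b)}=e^{bL_{-1}}\Phi_z,\qquad \Phi_{\la z}=\la^{L_0}\circ\Phi_z\circ\textstyle\bigotimes\la^{-L_0}.$$
\end{prop}
\begin{proof}
It is enough to consider $z\in\F^n$. Let $B$ be the finite dimensional space of blocks at $z$. For a local Artinian $\F$-algebra $R$, consider the group of polynomials $g\in R[x]$ congruent to $x$. Put $g^i(y)=g(z_i+y)-z_i$ and
$$A(g)\Phi=U(g)\circ\Phi\circ\textstyle\bigotimes U(g^i)^{-1}.$$
Substituting $g(x)$ for $x$ preserves $R[x,(x-z_i)^{-1}]$, so (\ref{cc}) shows that $A(g)\Phi$ is a block. Thus $A$ is a projective representation on $B\otimes R$, natural in $R$. By Lemma \ref{weight} it is a linear representation on the formal M\"obius group. The proposition says that $A(\tau_b)=A(\delta_\la)=1$.

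Let $P$ be a power of $p$ and $g=x+\e x^P$. Write the action of $g$ on $\End B$ by conjugation as $\sum\e^jA_j$. Since $\delta_\la g\delta_\la^{-1}=x+\la^{1-P}\e x^P$, the operator $A_j$ has weight $j(1-P)$ under the formal group of the $\delta_\la$. That group has only finitely many weights on $\End(\End B)$. So for large $P$ we have $A_j=0$ for all $j\geq1$, and $A(g)$ is a scalar.

Now $\tau_bg\tau_b^{-1}=\tau_{-\e b^P}\,g$. Hence $A(\tau_{-\e b^P})$ is a scalar for all nilpotent $\e$ and $b$, and the power series $A(\tau_b)$ is a scalar. It is then unchanged by $b\mapsto\la b$, so it equals $1$. Finally, (\ref{gauss}) gives $A(\delta_{(1-ab)^{-2}})=A(\sigma_{a-a'})$. The left side is a series in $ab$. Each nonconstant monomial $a^ib^j$ on the right has $i>j$, since $a-a'=-a^2b/(1-ab)$. So both sides are $1$.
\end{proof}

Let $I(M_1,M_2;N)$ be the space of blocks at $(1,0)$. Its elements $\Psi$ correspond to the \emph{intertwining operators}
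$$\Y(m_1,z)m_2=z^{L_0}\Psi(z^{-L_0}m_1,z^{-L_0}m_2),$$
and its dimension is the fusion rule of \cite{DR1}. For $\alpha\in\Z_p$, the symbol $z^\alpha$ obeys $(z+\e)^\alpha=z^\alpha(1+\e/z)^\alpha$. By Proposition \ref{cov}, $e^{z_2L_{-1}}\Y(m_1,z_{12})m_2$ is a horizontal block. In particular, $I(M_1,M_2;N)\cong I(M_2,M_1;N)$.

\begin{lem}\label{unit}
We have $I(V,M;N)\cong\Hom(M,N)$ and $I(M,M';V)\ne0$.
\end{lem}
\begin{proof}
The map $\Psi\mapsto\Psi(\1,\cdot)$ takes values in $\Hom(M,N)$. It is injective by (\ref{ward}) with $f=(x-1)^{-1}$, and the vertex operators of $M$ show that it is onto. The substitution $x\mapsto1/x$ shows, as in \cite[Section 5.5]{FHL}, that
$$\langle m_2,\Psi^*(m_1,\xi)\rangle=\langle\xi,\Psi(e^{L_1}(-1)^{\deg}m_1,m_2)\rangle$$
defines an isomorphism $I(M_1,M_2;N)\cong I(M_1,N';M_2')$. Apply this to $I(M,V;M)$ and use (A3).
\end{proof}

\section{Sewing}

We first need a version of Li's regular representation \cite{Li}. Attach modules to finitely many \emph{marked} points of $\P^1$, at least one of them finite, with a graded dual at $\infty$ if $\infty$ is marked. Let $P$ be their tensor product. Declare one or both of $0,\infty$ to be \emph{free} points, distinct from the marked ones, so that $\infty$ is either marked or free.

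Let $\D$ be the space of functionals $\theta$ on $P$ with the following property. For $v\in V$ and $\pi\in P$, the series $\theta(Y(v,\cdot)\pi)$ at the marked points are the expansions of one rational function $r_v(\theta,\pi;x)$. This function has poles only at marked and free points, and its pole orders at the free points are bounded independently of $\pi$.

\begin{lem}\label{reg}
The expansion of $r_v$ at a free point $0$ makes $\D$ a weak $V$-module. The expansion at a free point $\infty$ makes it a weak right $V$-module, and the two actions commute. A block with modules $K$ at $0$ and $N^*$ at $\infty$ {\rm(}whichever are free{\rm)} is the same as a homomorphism $K\otimes N^*\to\D$. This holds over any extension field of $\F$.
\end{lem}
\begin{proof}
Let $z_1$ be a finite marked point, put $x_j=z_1+y_j$, and let $k$ be a locality order for $u,v$. Consider
$$h=(y_1-y_2)^k\,\theta(Y(u,y_1)Y(v,y_2)\pi),$$
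with both operators acting at $z_1$. By locality it has bounded pole order in $y_1$ and $y_2$. Each coefficient in $y_2$ is a rational function of $x_1$, with pole orders bounded independently of the coefficient. The same holds with the variables exchanged. So $h$ is a polynomial divided by $D(x_1)D(x_2)$, where $D$ vanishes only at marked and free points.

Put $H=h/(x_1-x_2)^k$. The expansion of $H$ in $x_1$ at any marked point is $r_v(\theta,Y(u,\cdot)\pi;x_2)$, as one checks by expanding further in $x_2$ at $z_1$. Hence the coefficients of $H$ in $x_2$ at a free point show that the modes of $v$ preserve $\D$, and products of two vertex operators on $\D$ are expansions of $H$. The Laurent coefficients of $H$ along $x_1=x_2$ are the functions $r_{u_nv}(\theta,\pi;x_2)$, because this is so at $z_1$. This gives locality and associativity at each free point, and commutativity between them. The assertion on blocks restates their definition.
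\end{proof}

Since irreducible modules are simple with scalar endomorphisms, we obtain an independence statement. Let $K$ and $N$ run through the irreducibles, $\Phi$ through bases of blocks, and $e,\xi$ through bases of $K,N^*$. Then
\begin{equation}\label{indep}
\text{the functionals $\Phi(\xi,\,\cdot\,,e)$ on $P$ are linearly independent.}
\end{equation}

Let $\Psi$ be a block of type $(M_1,\dots,M_k;K)$ at $w$, and $\Phi$ a block of type $(K,M_{k+1},\dots,M_n;N)$ at $(z_*,z_{k+1},\dots,z_n)$. Let $\Psi_d$ be the component in $K(d)$, and put
$$\Phi\circ_t\Psi=\sum_{d\geq0}t^{\,d-\deg m_1-\cdots-\deg m_k}\,\Phi(\xi,\Psi_d(m_1,\dots,m_k),m_{k+1},\dots,m_n).$$
This is a block over $R((t))$ at the points $z_*+tw_1,\dots,z_*+tw_k,z_{k+1},\dots,z_n$. Indeed, expand $f=\sum f_j(x-z_*)^j$ in the region $|t|\ll|x-z_*|\ll1$. The terms of (\ref{ward}) at the first $k$ points add up to the insertion of $\sum f_jv_j$ between $\Psi$ and $\Phi$. The term at infinity minus the remaining terms is the same insertion.

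If $\Phi$ and $\Psi$ are horizontal, Proposition \ref{cov} shows that $t^{h_K-h_1-\cdots-h_k}\Phi\circ_t\Psi$ is horizontal. It also shows that this block does not depend on the choice of $z_*$ within the cluster.

\begin{prop}\label{sew}
Let $n\geq3$, $k=2$, $w=(1,0)$ and $z_*=0$, and let $z_3,\dots,z_n$ lie in a field $L\supset\F$. Let $K$ run through the irreducibles, and $\Phi$ and $\Psi$ through bases. Then the $\Phi\circ_t\Psi$ form a basis of the blocks over $L((t))$.
\end{prop}
\begin{proof}
Suppose there is a relation with coefficients in $L[[t]]$, not all divisible by $t$. Multiply it by $t^{\deg m_1+\deg m_2}$ and set $t=0$. We get a relation among the tensors $\sum_i\Phi(\cdot,e_i)\otimes\langle e_i^*,\Psi\rangle$, where $e_i$ is a basis of $K(0)$. This contradicts (\ref{indep}), applied to each factor.

Since $\B$ has constant rank, it is enough to prove spanning for $L=\F$. Let $\Theta$ be a block, and put $\widetilde\Theta=t^{\deg m_1+\deg m_2}\Theta$. We claim that the values of $\widetilde\Theta$ have bounded pole order in $t$. Repeat the proof of Lemma \ref{coh}, but for $i\geq3$ use $f=x^{\wt v}(x-z_i)^{-k}$. The total degree still drops, and $\xi$ stays in $N(0)^*$.

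For this $f$, and for $f=x^j$ with $j\geq\wt v$, the coefficient of $y^l$ at each of the first two points lies in $t^{\wt v-l}\F[[t]]$. This compensates for the change $\wt v-l-1$ in $\deg m_1+\deg m_2$. For $f=(x-z_i)^{-k}$ with $i\le2$, the coefficient of $y^l$ at the other of the two points is a multiple of $t^{-k-l}$, while $\deg m_1+\deg m_2$ drops by $k+l$. The remaining terms gain positive powers of $t$. So every value of $\widetilde\Theta$ is an $\F[[t]]$-combination of finitely many values, which proves the claim.

We may thus write $\widetilde\Theta=\sum_{d\geq0}t^d\theta_d(m_1\otimes m_2)$, where $\theta_d(m_1\otimes m_2)$ is a functional on $P=N^*\otimes M_3\otimes\cdots\otimes M_n$. Let $f\in\F(x)$ have poles only at $0,\infty,z_3,\dots,z_n$, with expansion $\sum f_jx^j$ at $0$. Then (\ref{ward}) reads
$$\theta_d(m)\circ\Big(v[f]_\infty-\sum_{i\geq3}v[f]_i\Big)=\sum_jf_j\,\theta_{d+\wt v-j-1}(\Delta_jm),\qquad \Delta_j=\sum_{l\geq0}\binom jlv_l\otimes1+1\otimes v_j.$$
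The right side vanishes if $f$ has a zero of order $d+\wt v$ at $0$. By the residue theorem, $\theta_d(m)$ lies in the space $\D$ with free point $0$, and $v_j\theta_d(m)=\theta_{d+\wt v-j-1}(\Delta_jm)$.

Therefore the external direct sum $W=\bigoplus_d\theta_d(M_1\otimes M_2)$ is an admissible module. Its map to $\D$ is a block $\Phi$. The map $\Psi=\sum\theta_d$ satisfies (\ref{ward}) at $(1,0)$ for $f=x^j$. It also does so for $f=(x-1)^{-k}$, by the identity for $\Theta$ with $(x-t)^{-k}$ expanded in powers of $t$. So $\Psi$ is a block of type $(M_1,M_2;W)$, and $\Theta=\Phi\circ_t\Psi$.

By rationality, $W$ is a direct sum of irreducibles $K_\alpha$ starting in degrees $d_\alpha$. Hence $\Theta=\sum t^{d_\alpha}\Phi_\alpha\circ_t\Psi_\alpha$. By Lemma \ref{coh}, only finitely many $\alpha$ with given $d_\alpha$ have $\Psi_\alpha\neq0$. So $\Theta$ lies in the required span.
\end{proof}

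Let $\Gamma$ be a planar binary tree with leaves $1,\dots,n$ in any order. For a vertex $\nu$ put $z_\nu=z_a-z_b$, where $a$ and $b$ are the last leaves of its two branches. If $\nu$ has a parent $\nu'$, put $t_\nu=z_\nu/z_{\nu'}$. Compose intertwining operators along $\Gamma$, with an irreducible module $K_\nu$ as the output at $\nu$. The result is a horizontal block. Up to a power of $z_{\rm root}$, its coefficients lie in
\begin{equation}\label{tree}
\prod_\nu t_\nu^{\alpha_\nu}\cdot\F[[t_\nu]][t_\nu^{-1}],\qquad \alpha_\nu=h_{K_\nu}-\sum_{i\text{ below }\nu}h_i.
\end{equation}
By Proposition \ref{sew} and induction on $n$, compositions of basis elements form a basis of $\B$ over the corresponding field of fractions. We call it the \emph{$\Gamma$-basis}.

\section{Algebraicity}

\begin{thm}\label{rat}
Every $h_X$ is rational, and hence lies in $\Z_{(p)}$.
\end{thm}
\begin{proof}
Restrict the bundle of type $(X,X,X';X)$ to the points $(x,1,0)$, with $x\in\P^1\setminus\{0,1,\infty\}$. Its rank $r$ is positive by Lemma \ref{unit}. The $\Gamma$-bases have exponents $h_K-2h_X$ at $0$ and at $1$, and $h_K$ at $\infty$. Let $e$ generate $\det\B$. At the $i$th puncture, $\det\B$ has a horizontal section $t^{\alpha_i}\varphi_i(t)e$, where $\varphi_i\in\F((t))^\times$ and $\alpha_i$ is the sum of the exponents.

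Let $P$ be a power of $p$. By Cartier descent, there is an invertible function $f$ such that $fe$ is killed by the divided derivatives of orders $1,\dots,P-1$. The order of $f$ at the $i$th puncture is then congruent to $\alpha_i+\operatorname{ord}\varphi_i$ modulo $P$. These orders add up to zero and $P$ is arbitrary, so $\sum\alpha_i\in\Z$. That is,
\begin{equation}\label{vafa}
4r\,h_X-\sum_K\mu_Kh_K\in\Z,\qquad \mu_K\in\Z_{\geq0},\quad\sum_K\mu_K=3r.
\end{equation}
As $X$ varies, this is a strictly diagonally dominant linear system with integer coefficients. Its solution is rational.
\end{proof}

\begin{lem}\label{finmon}
A stratified bundle on a smooth projective geometrically connected variety $Y$ over a finite field $\F_q$ becomes trivial on a finite \'etale cover of $Y_\F$.
\end{lem}
\begin{proof}
Let $\phi$ be the $q$-Frobenius of $Y$. By Katz's theorem \cite[Theorem 1.3]{Gi}, the bundle is given by vector bundles $E_r$ on $Y$, $r\geq0$, with isomorphisms $\phi^*E_{r+1}\cong E_r$. The Chern numbers of each $E_r$ are infinitely $p$-divisible, so all $E_r$ have the Hilbert polynomial of a trivial bundle. Also $\mu_{\max}(E_r)\le q^{-r}\mu_{\max}(E_0)$. Bundles with fixed Hilbert polynomial and bounded $\mu_{\max}$ form a bounded family \cite[Section 4]{La}. Since $\F_q$ is finite, the $E_r$ fall into finitely many isomorphism classes.

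The operation $\phi^*$ maps the set of classes that occur infinitely often onto itself, so it permutes them. Every $E_r$ is an iterated pull-back of such a class, and is therefore Frobenius periodic. A periodic bundle is trivialized by a finite \'etale cover \cite{LS}. One connected cover trivializes all the $E_r$, and on it the isomorphisms $\phi^*E_{r+1}\cong E_r$ are constant matrices.
\end{proof}

Fix $\ell$ prime to $p$ with $\ell h_M\in\Z$ for all $M$. Normalize $z_n=0$ and adjoin roots $u_{ij}$ with $u_{ij}^\ell=z_{ij}$ for $i<j$. Let $Y_n^\circ$ be the quotient of this cover by simultaneous scaling of the $u_{ij}$. Let $Y_n$ be the normalization of $\overline M_{0,n+1}$ in $Y_n^\circ$.

The space $\overline M_{0,n+1}$ is covered by charts indexed by trees, with coordinates $t_\nu$. In such a chart each $z_{ij}/z_{\rm root}$ is a unit times a monomial in the $t_\nu$. So $Y_n$ is smooth and projective over $\Z[1/\ell]$. We call the points above the origins of the charts \emph{corners}. Local coordinates at a corner are $\ell$th roots $s_\nu$ of $\pm t_\nu$, and every boundary divisor contains a corner. For example, $Y_3$ is the Fermat curve.

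By Proposition \ref{cov}, the action $\Phi\mapsto\la^{\ell L_0}\Phi\la^{-\ell L_0}$ descends $\B$ to a stratified bundle $\E$ on $Y_n^\circ$.

\begin{thm}\label{alg}
The bundle $\E$ extends to a stratified bundle on $Y_n$. The horizontal sections of the extension form an \'etale local system $\L$ with finite monodromy, and the $\Gamma$-basis is a basis of the stalk of $\L$ at each corner of type $\Gamma$. In particular, all matrix coefficients of compositions of intertwining operators are algebraic functions of $z_1,\dots,z_n$.
\end{thm}
\begin{proof}
By (\ref{tree}), the $\Gamma$-basis consists of horizontal sections of $\E$ over $\F[[s_\nu]][s_\nu^{-1}]$. Its determinant generates a nonzero ideal that is stable under all differential operators, hence the unit ideal. So it is a basis over this ring.

Take a coherent extension of $\E$ to $Y_n$, and let $\overline\E$ be the sheaf of meromorphic sections that it generates under the differential operators of $Y_n$. In the $\Gamma$-basis these operators act only on coefficients. Hence $\overline\E$ has bounded poles along every divisor through a corner, that is, along the whole boundary. So $\overline\E$ is coherent and stratified, and thus locally free.

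By Lemma \ref{ff} and the uniqueness of $e^{bL_{-1}}$, the construction can be carried out over a finite field. Lemma \ref{finmon} now gives $\L$. The horizontal elements of $\F[[s_\nu]][s_\nu^{-1}]$ are constant, so the $\Gamma$-basis is a basis of the stalk.
\end{proof}

\section{The ribbon structure}

Let $\W$ be the ring of Witt vectors of $\F$, and fix an embedding $\W\subset\C$. Then $\zeta=e^{\pi i/\ell}$ lies in $\W$, which gives a meaning in $\F$ to $e^{\pi i\alpha}$ for $\alpha\in\frac1\ell\Z$.

For a proper $\W$-scheme, restriction to the special fibre is an equivalence on finite \'etale covers \cite[X, 2.1]{SGA}. Thus local systems of $\F$-vector spaces with finite monodromy lift uniquely, together with their morphisms, and compatibly with pull-back. In this way $\L$ gives a local system on $Y_n(\C)$. Its stalks at a $\W$-point are canonically the same in both characteristics.

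Let $\mathcal C$ be the category of finite direct sums of irreducible $V$-modules. Define
$$M_1\boxtimes M_2=\bigoplus_KI(M_1,M_2;K)^*\otimes K$$
for irreducibles, and extend additively.

\begin{thm}\label{ribbon}
$\mathcal C$ is a ribbon fusion category with unit $V$, duals $M'$ and twist $\theta_M=e^{2\pi ih_M}$.
\end{thm}
\begin{proof}
\emph{Associativity.} Let $\Delta_n\subset Y_n(\C)$ be the closure of the locus where all $u_{ij}$ are positive. Then $\Delta_3$ is an interval and $\Delta_4$ is a pentagon. Their vertices are corners $y_\Gamma$, one for each bracketing $\Gamma$ of $M_1,\dots,M_n$, and they are $\W$-points. At $y_\Gamma$ we have $u_{ij}/u_{i'j'}=1$ whenever both pairs straddle the two branches of the same vertex. By Theorem \ref{alg}, composition identifies $\Hom(M_\Gamma,N)$ with the stalk of $\L$ at $y_\Gamma$, where $M_\Gamma$ is the bracketed product. Define the associator by parallel transport along $\Delta_3$.

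Each edge of $\Delta_4$ lies in a boundary divisor $D$ of $Y_4$, along which two or three consecutive points collide. The three roots belonging to the resulting three-point configuration identify $D$ with $Y_3$ over $\W$, and the edge with $\Delta_3$. Sew an intertwining operator with a local horizontal three-point block. The result is a horizontal section on a punctured formal neighborhood of an \'etale open subset of $D$, hence a section of $\L|_D$.

We obtain a morphism from a direct sum of three-point local systems to $\L|_D$, first on a dense open subset and then on all of $D$. At the two ends of the edge it takes $\Gamma$-bases to $\Gamma$-bases. This morphism lifts to $\W$. So transport along the edge is the associator that the pentagon axiom assigns to that edge. Since $\Delta_4$ is simply connected, the pentagon axiom holds. By Lemma \ref{unit}, $V$ is a unit object in the sense of \cite[Definition 2.1.1]{EGNO}.

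\emph{Braiding.} Put $u_{ji}=\zeta u_{ij}$ for $i<j$, and take $z_{ji}^{1/\ell}=u_{ji}$. The equation
$$e^{z_2L_{-1}}\Y(m_1,z_{12})m_2=e^{z_1L_{-1}}\Y'(m_2,z_{21})m_1$$
defines an isomorphism $\Y'\mapsto\Y$, and hence $c:M_1\boxtimes M_2\to M_2\boxtimes M_1$. The double braiding acts on $I(M_1,M_2;K)$ by $\theta_K\theta_{M_1}^{-1}\theta_{M_2}^{-1}$.

Fix $z_2=1$ and $z_3=0$, and let $z_1$ range over the closed lower half plane. Take $u_{23}=1$, and take the arguments of $z_{12}$ and $z_{13}$ in $[-\pi,0]$. This gives a closed triangle in $Y_3(\C)$. Its sides lie over $[1,\infty]$, $[0,1]$ and $[-\infty,0]$. After relabelling, they are the intervals $\Delta_3$ for the orders $123$, $213$ and $231$, so transport along them gives the three associators. The two $\Gamma$-bases at the vertices $z_1=1$, $0$, $\infty$ differ respectively by
$$c_{M_1,M_2}\boxtimes1,\qquad 1\boxtimes c_{M_1,M_3},\qquad c_{M_1,M_2\boxtimes M_3}.$$
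The triangle is simply connected, which gives the first hexagon axiom. The upper half plane, with $\zeta^{-1}$ in place of $\zeta$, gives the second.

\emph{Rigidity.} We use \cite[Theorem 1.1]{EP}. In a semisimple braided category over any field, with finite dimensional morphism spaces and scalar $\End(\1)$, a simple object $X$ is rigid if the unit is a summand of some $Y\boxtimes X$ and $\dim\End(X^{\boxtimes n})<n!$ for some $n$. The first condition is Lemma \ref{unit}. The second holds because there are finitely many simple objects. So $\mathcal C$ is rigid, and $X'$ is dual to $X$. Finally, $\theta_{X'}=\theta_X$ by Lemma \ref{weight}.
\end{proof}

\section{Conformal blocks on elliptic curves}

An irreducible module $X$ is \emph{transparent} if its double braiding with every module is trivial. Equivalently, $h_K\equiv h_X+h_W\pmod\Z$ whenever $I(X,W;K)\ne0$. In this section we prove that $V$ is the only transparent irreducible module.

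Let $E$ be a Weierstrass elliptic curve over a Noetherian $\F$-algebra $R$, with origin $o$. Let $y$ be a formal coordinate at $o$, with formal group law $G$. Translation gives a coordinate at every point. Put
$$\gamma_y(y')=G(y,y')-y,\qquad Y^E(v,y)=Y(U(\gamma_y)v,y).$$
Let $z\in E(R)$ be disjoint from $o$. A \emph{block} at $z$ is a linear map $\Theta:X\otimes X'\to R$ such that $\Theta(Y^E(v,y)m,m')$ and $\Theta(m,Y^E(v,y)m')$ are the expansions at $z$ and $o$ of one regular function on $E\setminus\{z,o\}$. Equivalently, $\Theta$ kills the images of the operators
\begin{equation}\label{ell}
\Res_z fY^E(v,y)\otimes1+1\otimes\Res_o fY^E(v,y),\qquad f\in H^0(E\setminus\{z,o\},\Omega^1).
\end{equation}

By (\ref{cc}), $U(\rho)$ transforms $Y^E(v,y)$ into the corresponding operator for the vector $U(\rho)v$ and the coordinate $\rho(y)$. So the blocks do not depend on the choice of coordinate. For $g(y)=G(y,\e)$ with $\e$ nilpotent, (\ref{cc}) also gives
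$$U(g)Y^E(v,y)U(g)^{-1}=Y^E(v,G(y,\e)).$$
Thus $U(g)\otimes1$ identifies the blocks at $z$ with those at $z+\e$, canonically up to a scalar.

\begin{lem}\label{ellcoh}
The quotient of $X\otimes X'\otimes R$ by the images of {\rm(\ref{ell})} is finitely generated.
\end{lem}
\begin{proof}
For $k\geq2$ and either of the two points, there is a form $f$ with a pole of order $k$ and invertible leading coefficient at that point, and regular at the other. In the filtration of Lemma \ref{gr}, the symbol of $Y^E(a^i,y)$ is an invertible power series times that of $Y(a^i,y)$. So the relations eliminate the symbols $a^i_{-k}$ with $k\geq2$ in both factors. Finitely many symbols remain, and they are nilpotent.
\end{proof}

Let $R$ be a field or a discrete valuation ring. As $z$ varies, the dual of this quotient is a reflexive sheaf on a regular scheme of dimension at most two. It is thus a vector bundle $\B_E$ on $E\setminus\{o\}$. The scalars cancel in $\mathcal F_E=\mathcal End(\B_E)$, so $\mathcal F_E$ is stratified relative to $R$.

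\begin{prop}\label{tate}
Let $E=\mathbb G_m/q^\Z$ be the Tate curve over an algebraic closure of $\F((q))$. Let $X\not\cong V$ be transparent. Then $\mathcal F_E$ extends to a stratified bundle on $E$ whose monodromy group is finite, cyclic and nontrivial.
\end{prop}
\begin{proof}
We use the coordinate $y=x/z-1$ at $z$, so that $Y^E(v,y)=(1+y)^{\wt v}Y(v,y)$. The proof has three steps.

1) \emph{Traces.} Let $\mathbb B_W$ be the space of horizontal blocks of type $(X,X',W;W)$ at the points $(z,1,0)$, and put $\mathbb B=\bigoplus_W\mathbb B_W$. By transparency, all exponents at $z=0,1,\infty$ are integers. The local system of Theorem \ref{alg} is therefore unramified on $\P^1$, and hence trivial. So the coefficients of each $\Phi\in\mathbb B_W$ lie in $\F(z)$. Also $2h_X\in\Z$. Put $z=w^2$ and
$$\Theta_\Phi(z)(m,m')=\sum_{d\geq0}q^{h_W+d}\tr_{W(d)}\Phi_z(z^{L_0}m,m',\cdot).$$
The $\Gamma$-bases show that the $d$th trace has a pole of bounded order at $z=1$, and poles of order at most $d+O(1)$ at $0$ and $\infty$. So the series converges to a meromorphic function on $|q|<|z|<|q|^{-1}$.

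For $\Y_1\in I(X,K;W)$ and $\Y_2\in I(X',W;K)$, cyclicity of the trace gives
$$\tr_W\Y_1(z^{L_0}m,z)\Y_2(m',1)q^{L_0}=\tr_K\Y_2(m',1)\Y_1((qz)^{L_0}m,qz)q^{L_0}.$$
The products on the left give the $\Gamma$-basis of $\mathbb B$ at $\infty$, and those on the right give the $\Gamma$-basis at $0$. Hence
$$\Theta_\Phi(z)=\Theta_{B\Phi}(qz)$$
for an automorphism $B$ of $\mathbb B$. It maps $\mathbb B_V\ne0$ into $\mathbb B_{X'}$, so it is not a scalar. It has finite order $n$, because it is defined over $\overline\F_p$. Thus the coefficients of $\Theta_\Phi$ extend to meromorphic functions of $w$ with period $q^{n/2}$. These are rational functions on an \'etale cover $E'$ of $E$.

2) \emph{The traces are horizontal blocks.} It suffices to check this at the infinitely many points $z\in\F\setminus\{0,1\}$. For $v\in V$, take the rational function of $x$ attached to $\Phi_z$, multiply it by $x^{\wt v}$, and form the same weighted sum of traces. As in 1), the sum converges on $|q|<|x|<|q|^{-1}$. By cyclicity it is invariant under $x\mapsto qx$. It is the elliptic function required in the definition of a block. For $g(y)=\e+(1+\e)y$ we may take $U(g)=e^{\e L_{-1}}(1+\e)^{L_0}$, and the horizontality of $\Phi$ gives $\Theta_\Phi(z(1+\e))=\Theta_\Phi(z)\circ(U(g)\otimes1)$.

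3) \emph{The traces form a basis.} Fix $z\in\F\setminus\{0,1\}$. By (\ref{indep}), the leading terms $\tr_{W(0)}\Phi_z$ are independent as $\Phi$ runs through bases of the $\mathbb B_W$. It remains to bound the dimension of the space of blocks at $z$ by $\dim\mathbb B$.

Use (\ref{ell}) for $dx/x$ and for the forms $\sum_{j\in\Z}f_0(q^jx)\,dx/x$. Here $f_0\in\F(x)$ has poles only at $z$ and $1$, and vanishes at $0$ and $\infty$. These relations are defined over $\F[[q]]$. The quotient by them is finitely generated over $\F[[q]]$, by the proof of Lemma \ref{ellcoh}. So it is enough to bound the space of functionals $\theta$ that satisfy the relations modulo $q$.

After rescaling by $z^{\deg}$, such a $\theta$ kills $v[f]_z+v[f]_1$ for $f=x^{\wt v-1}f_0$ and for $f=x^{\wt v-1}$. By the residue theorem, the first family of relations says that $\theta$ lies in the space $\D$ with free points $0$ and $\infty$, and is killed by the lowering modes of both actions. Since $V\otimes V$ is rational, Lemma \ref{reg} expresses $\theta$ through blocks of types $(X,X',W;W_1)$, evaluated on $W(0)\otimes W_1(0)^*$. The relations for $f=x^{\wt v-1}$ say that the two actions of $A(V)$ agree on $\theta$. By Schur's lemma, $\theta$ is a sum of traces $\tr_{W(0)}\Phi_z$. This is the required bound.

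So the $\Theta_\Phi$ trivialize $\mathcal F_E$ on $E'$. The deck transformation $w\mapsto-w$ acts on them by a scalar, and $w\mapsto q^{1/2}w$ acts by $B^{-1}$. The monodromy group of $\mathcal F_E$ is therefore generated by conjugation by $B$.
\end{proof}

\begin{thm}\label{nondeg}
Every transparent irreducible module is isomorphic to $V$.
\end{thm}
\begin{proof}
Suppose that $X\not\cong V$ is transparent. Let $E$ be an elliptic curve over $L=\F(j)$ with invariant $j$. It becomes the Tate curve over the algebraic closure of $\F((q))$. \'Etale covers of $E$ and horizontal sections are unaffected by extensions of an algebraically closed constant field. By Proposition \ref{tate}, $\mathcal F_E$ therefore extends over $E_{\bar L}$, with a nontrivial finite cyclic monodromy group $H$.

Since $\mathcal F_E$ is defined over $L$, the kernel of $\pi_1(E_{\bar L})\to H$ is stable under the Galois group of $L$. If a prime $r\ne p$ divided $|H|$, we would obtain a Galois stable line in $E[r]$. This contradicts Igusa's theorem \cite{I} that the modular polynomial of level $r$ is irreducible over $\F(j)$.

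So $H$ is a $p$-group. Then the extension of $\mathcal F_E$ contains a stratified subbundle $\G$ which is a nonsplit extension of $\O$ by $\O$. Choose a finite extension of $L$ over which this is defined, and in it a discrete valuation ring $A\supset\F$ over which $E$ has good supersingular reduction. Saturating $\G$ in $\mathcal F_{E_A}$ extends it to the complement of one closed point of the regular surface $E_A$. Its direct image on $E_A$ is reflexive, hence a vector bundle, and is stratified relative to $A$. We still call it $\G$.

Scale a horizontal section so that it is regular and nonzero on the special fibre. It then vanishes nowhere. Applying this to $\G$ and then to the quotient, we see that $\G$ is an extension of $\O$ by $\O$ over $A$. Its Frobenius descents $\G_r$ have extension classes
$$e_r\in H^1(E_A^{(p^r)},\O)\cong A,$$
and $e_r$ is the pull-back of $e_{r+1}$ under the relative Frobenius. This pull-back vanishes modulo the maximal ideal, because the special fibre is supersingular. Hence each $e_r$ lies in every power of the maximal ideal, and $e_r=0$. All the $\G_r$ are thus trivial, so $\G$ is trivial as a stratified bundle. This is a contradiction.
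\end{proof}

\section{The Verlinde formula}

We can now prove the main result of the paper.

\begin{thm}\label{main}
Let $p$ be odd, and let $V$ be a vertex operator algebra over $\overline\F_p$ satisfying {\rm(A1)--(A3)}.

(1) The weights $h_M$ lie in $\Z_{(p)}$, and the matrix coefficients of compositions of intertwining operators are algebraic functions.

(2) The finite direct sums of irreducible $V$-modules form a modular tensor category $\mathcal C$ under the fusion product, with twist $e^{2\pi ih_M}$.

(3) $\mathcal C$ lifts to a modular tensor category over $\C$ with the same fusion rules and with twist $e^{2\pi ih_M}$. In particular, the fusion rules of $V$ are given by {\rm(\ref{ver})}, where $S$ is the normalized $S$-matrix of the lift.
\end{thm}
\begin{proof}
Part (1) is Theorems \ref{rat} and \ref{alg}. By Theorems \ref{ribbon} and \ref{nondeg}, $\mathcal C$ is a ribbon fusion category with trivial M\"uger center. Over an algebraically closed field, this is equivalent to the invertibility of the $S$-matrix \cite[Theorem 1.1]{S}. This proves (2).

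The columns of the unnormalized $S$-matrix give distinct characters of the fusion ring. Their orthogonality shows that the square of this matrix is $\dim\mathcal C$ times a permutation matrix. So $\dim\mathcal C\neq0$ in $\F$. By \cite[Section 9]{ENO}, fusion categories of nonzero dimension, their braidings and the tensor functors between them lift to $\W$. The lifts are unique up to isomorphisms that reduce to the identity.

Apply the uniqueness to the identity functor equipped with the double braiding. It shows that $\theta$ lifts to a balancing $\tilde\theta$. The ratio $\tilde\theta_{M'}/\tilde\theta_M$ is a character of the finite universal grading group with values in the torsion-free group $1+p\W$. So it is trivial, and the lift is ribbon. Its $S$-matrix is invertible, since this is true modulo $p$.

By Vafa's theorem the $\tilde\theta_M$ are roots of unity. Roots of unity in $\W$ are determined by their reductions, so $\tilde\theta_M=e^{2\pi ih_M}$. Extend scalars to $\C$ and apply the Verlinde formula for modular tensor categories \cite[Section 8.14]{EGNO}.
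\end{proof}

Finally, we show that not every modular tensor category of nonzero dimension over $\F$ arises in this way.

\begin{thm}\label{fib}
Let $V$ be as in Theorem \ref{main}, and let $p\equiv\pm2\pmod5$. Then no irreducible module $X$ satisfies $X\boxtimes X\cong V\oplus X$.
\end{thm}
\begin{proof}
Suppose that $X$ does, and put $h=h_X$. Then $X\cong X'$, and (\ref{vafa}) gives $5h\in\Z$. If $h\in\Z$, then $X$ generates a symmetric fusion category. Such a category has a tensor functor to ${\rm Ver}_p$ \cite{O}, so its Frobenius--Perron dimensions lie in $\Q(e^{2\pi i/p})$. This is false for $(1+\sqrt5)/2$. Hence $h\notin\Z$.

The rank two local system in the proof of Theorem \ref{rat} has exponents $-2h,-h$ at $0$ and at $1$, and $0,h$ at $\infty$. Tensor it with $(x(1-x))^{4h}$. The exponents become $\pm2h$ modulo $\Z$ at all three points. Applying $\la\mapsto\la^p$ to the monodromy representation multiplies the exponents by $p$. So we may assume that we have a local system $\mathcal K$ with exponents $\pm\frac25$ at all three points, which is unramified on $Y_3$.

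At each puncture, choose multivalued sections $\kappa_\pm$ of $\mathcal K$ such that $e_\pm=t^{\pm2/5}\kappa_\pm$ are single valued. The $e_\pm$ extend $\mathcal K\otimes\O$ to a bundle $\mathcal V$ of degree $0$ on $\P^1$. Since $h^0(\mathcal V(1))\geq4$, there is a nonzero map $\O(-1)\to\mathcal V$ whose value at each puncture is a multiple of $e_+$. In the basis $\kappa_\pm$, this map is divisible by $t^{2/5}$.

Pull back to $Y_3$, which has degree $\ell^2$ over $\P^1$. We obtain a line subbundle of $\mathcal K\otimes\O_{Y_3}$ of degree at least $\ell^2(-1+\frac65)>0$. This is impossible, because $\mathcal K\otimes\O_{Y_3}$ becomes trivial on a finite cover.
\end{proof}

\end{document}
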